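\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,fullpage}
\usepackage{hyperref}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Injectivity of the unipotent Kummer map for curves of arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 Mochizuki proved in \cite{Moc} that a rational point of a hyperbolic curve over a $p$-adic field is determined by the Galois action on its torsor of pro-$p$ paths. Kim's method \cite{Kim} works with the coarser torsor of $\Qp$-unipotent paths. Passing to this torsor kills torsion classes at every step of the lower central series, which leaves the question of whether it still determines the point.

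 We show that it does, for every hyperbolic curve and with no hypothesis on the reduction of the curve or of its Jacobian. The metabelian quotient is enough, and so is a quotient of finite depth. This gives the injectivity half of the section conjecture for the $\Qp$-unipotent fundamental group over every sub-$p$-adic field. The proof turns a Galois-fixed unipotent path into functions of bounded degree on all the layers of a $\Zp$-tower of coverings.
\end{abstract}

\maketitle

\section{Preliminaries on paths and semi-abelian varieties}

\subsection{Unipotent Kummer maps}

Unless we say otherwise, $K$ is a finite extension of $\Qp$, with absolute Galois group $G_K$. A \emph{hyperbolic curve} over $K$ is a smooth geometrically connected curve $X$ of negative Euler characteristic. We write $\overline X$ for its smooth compactification, and call the geometric points of $\overline X\setminus X$ \emph{cusps}. By the \emph{Jacobian} $J$ of $X$ we mean the generalized Jacobian of $\overline X$ for the reduced divisor of cusps. Thus a divisor on $X$ is zero in $J$ if and only if it is the divisor of a function equal to $1$ at every cusp.

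Let $x,y\in X(K)$, and let $\Pi$ be the maximal pro-$p$ quotient of $\pi_1(X_{\Kb},x)$. A pro-$p$ path $\delta$ from $x$ to $y$ defines a cocycle
\[ c(g)=\delta^{-1}g(\delta)\in\Pi\qquad(g\in G_K). \]
Let $U$ be the maximal \emph{metabelian} quotient of the $\Qp$-pro-unipotent completion of $\Pi$, and let $U_m$ be the largest quotient of $U$ of nilpotency class at most $m$. We identify these groups with their $\Qp$-points. Pushing out the torsor of pro-$p$ paths gives torsors $P(x,y)$ and $P_m(x,y)$ under $U$ and $U_m$. We have $U_1=V_pJ$, and the class of $P_1(x,y)$ is the Kummer class of $y-x\in J(K)$.

\begin{definition}
 We write $x\sim y$ if $P(x,y)$ has a $G_K$-fixed point, and $x\sim_m y$ if $P_m(x,y)$ has one.
\end{definition}

So $x\sim y$ means that $c(g)=u^{-1}g(u)$ for some $u\in U$. For a base point $o\in X(K)$, the \emph{Kummer maps} $j$ and $j_m$ send $x$ to the classes of $P(o,x)$ and $P_m(o,x)$ in non-abelian $H^1$. Their fibres are the equivalence classes for $\sim$ and $\sim_m$. Both relations are preserved by morphisms of curves and by extension of the base field.

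\begin{proposition}
 \label{prop:limit}
 If $x\sim_m y$ for all $m$, then $x\sim y$. If $x\sim_m y$ over a finite extension of $K$, then $x\sim_m y$ over $K$.
\end{proposition}

\begin{proof}
 When it is non-empty, the fixed locus in $P_m(x,y)$ is a torsor under the unipotent group $U_m^{G_K}$. The images in it of the fixed loci of higher depth are torsors under a decreasing sequence of unipotent subgroups, so they stabilize. Hence the inverse limit is non-empty. The second claim holds because a finite group has trivial $H^1$ with values in a unipotent group in characteristic $0$.
\end{proof}

\subsection{Summary of earlier results}

A field is \emph{sub-$p$-adic} if it embeds in a finitely generated extension of $\Qp$. The closest result to ours is the following one, which we shall not use.

\begin{theorem}[{Mochizuki, \cite[Theorem 19.1]{Moc}}]
 \label{thm:moc}
 Two rational points of a hyperbolic curve over a sub-$p$-adic field which are joined by a Galois-fixed pro-$p$ path are equal.
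\end{theorem}

A fixed unipotent path may have unbounded denominators, so this theorem does not apply to it. The difficulty is visible in depth one, where $x\sim_1y$ whenever $y-x$ is torsion. For curves of good reduction, Kim \cite{Kim} describes the unipotent Kummer map by iterated Coleman integrals and proves that its image is Zariski dense. For $\QQ_\ell$-unipotent paths with $\ell\ne p$, Betts and Dogra \cite{BD} determine the fibres: the map sees only the position of a point on the reduction graph. Theorem \ref{thm:main} below determines the fibres when $\ell=p$.

\subsection{Kummer classes in division fields}

Let $A$ be a semi-abelian variety over $K$. The group $A(K)$ is the product of a finite group and a group of the form $\ZZ^a\times\Zp^b$. So the kernel of $A(K)\to H^1(K,V_pA)$ is the finite torsion subgroup, and the kernel $\bigcap_n p^nA(K)$ of $A(K)\to H^1(K,T_pA)$ is its prime-to-$p$ part. Also $(V_pA)^{G_K}=0$.

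We shall use Raynaud's uniformization \cite{BL}. After a finite extension of $K$, an abelian variety is the analytic quotient $\mathcal E/\Omega$, where $\mathcal E$ is an extension of an abelian variety of good reduction by a split torus, and $\Omega$ is a lattice with trivial Galois action. The lattice is zero exactly when the reduction is good.

\begin{proposition}
 \label{prop:division}
 Let $B$ be $\Gm$ or an abelian variety with good reduction over $K$, and let $L=K(B[p^\infty])$. If a point of $A(K)$ has Kummer class zero in $H^1(L,V_pA)$, then it is torsion.
\end{proposition}

\begin{proof}
 We are free to enlarge $K$. So we may assume that $V=V_pA$ has a subrepresentation $V'$ such that $G_K$ acts trivially on $V/V'$, and such that $V'$ is an iterated extension of copies of $\Qp(1)$ and of $V_pA_0$, for an abelian variety $A_0$ with good reduction. Put $\mathcal G=\Gal(L/K)$, $W=V^{G_L}$ and $W'=W\cap V'$. By inflation--restriction, it suffices to show that $H^1(\mathcal G,W)=0$.

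 Let $\mathfrak g\subseteq\End(V_pB)$ be the Lie algebra of $\mathcal G$. We claim that a finite-dimensional irreducible $\mathfrak g$-module $I$ with $H^1(\mathfrak g,I)\neq0$ is a subquotient of the adjoint module. If $I$ is trivial, this holds because $H^1(\mathfrak g,I)=\Hom(\mathfrak g^{\mathrm{ab}},I)$. Otherwise let $\mathfrak k$ be the kernel of the action. Then $\mathfrak g/\mathfrak k$ is reductive and $H^1(\mathfrak g/\mathfrak k,I)=0$. So $H^1(\mathfrak g,I)$ injects into $\Hom_{\mathfrak g}(\mathfrak k,I)$, which proves the claim.

 By Lazard \cite[V.2.4.10]{Laz}, $H^1(\mathcal G,W')$ injects into $H^1(\mathfrak g,W')$. Suppose it is non-zero. By the claim, over some finite extension of $K$ the representation $\End(V_pB)$ has an irreducible subquotient in common with $\Qp(1)$ or with $V_pA_0$. These three representations are crystalline, and the eigenvalues of the linearized crystalline Frobenius on them are Weil numbers of weights $0$, $-2$ and $-1$ respectively \cite{KM}. This is a contradiction, so $H^1(\mathcal G,W')=0$.

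 Since $W^{\mathcal G}=0$, the trivial representation $W/W'$ injects into $H^1(\mathcal G,W')$. Hence $W=W'$, and we are done.
\end{proof}

\begin{remark}
 Frobenius weights are used to kill the cohomology of $\mathcal G$ by Coates, Sujatha and Wintenberger \cite{CSW}. The proposition allows $A$ to have any reduction, but not $B$. If $B$ is a Tate curve and $A=\Gm$, then the Tate parameter is a counterexample. This is the reason for the choice of tower in \S\ref{sect:choice}.
\end{remark}

\subsection{Discs}

\begin{proposition}
 \label{prop:schwarz}
 For each $\rho<1$ there is an integer $e$, depending only on $\rho$ and $p$, with the following property. Let $A/\Kb$ be an abelian variety, or an extension of an abelian variety of good reduction by a torus. Then there is a torsion-free subgroup $A^\circ\subset A(\Cp)$ such that $p^eF(t)\in A^\circ$ whenever $F$ is an analytic map from the closed unit disc over $\Cp$ to $A$, with $F(0)=0$, and $|t|\le\rho$.
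\end{proposition}

\begin{proof}
 In both cases $A=\mathcal E/\Omega$ as above, with $\Omega$ possibly zero. The disc is simply connected as a Berkovich space, so $F$ lifts to $\mathcal E$. The induced map to the abelian quotient of $\mathcal E$ has constant reduction, since an abelian variety contains no rational curves. The torus bundle is trivial over the residue polydisc of the origin. The toric coordinates of $F$ are then units on the disc taking the value $1$ at $0$, so they reduce to $1$.

 Thus $F$ takes values in the formal group of $\mathcal E$. This is an open unit polydisc, with a group law over $\mathcal O_{\Cp}$, and it embeds in $A$. The coordinates of $F$ are bounded by $1$ and vanish at $0$, so $\|F(t)\|\le|t|$. For every integer $r$ we have $\|[r]z-rz\|\le\|z\|^2$. It follows that the subgroup $A^\circ=\{z:\|z\|<|p|\}$ is torsion-free. It also follows that $\|[p]z\|\le\max(|p|,\rho)\|z\|$ when $\|z\|\le\rho$, which gives $e$.
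\end{proof}

\section{Cyclic towers over general curves}

Throughout this section $X$ is a hyperbolic curve over $K$, and $x,y\in X(K)$ satisfy $x\sim y$.

\subsection{From unipotent paths to finite coverings}
\label{sect:tower}

The metabelian fundamental group has been studied through towers of abelian coverings since the work of Ihara \cite{Iha} and Deligne \cite{Del} on the thrice-punctured line. We use this relation to pass from the formal neighbourhood of the trivial character to characters of finite order.

Let $\psi:\Pi\to\Zp$ be a continuous surjection, and let $L\subseteq\Kb$ be an extension of $K$ such that $H=G_L$ fixes $\psi$. Choose $s\in\Pi$ with $\psi(s)=1$. Put $N=\ker\psi$ and $M=N^{\mathrm{ab}}$, and let $\sigma$ be the automorphism $v\mapsto s^{-1}vs$ of $M$. Setting $T=\sigma-1$ makes $M$ a module over $\Lambda=\Zp[[T]]$. It is finitely generated, because $M/TM$ embeds in $\Pi^{\mathrm{ab}}$. The action of $H$ on $M$ is $\Lambda$-linear.

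\begin{proposition}
 \label{prop:generic}
 There are a path $\delta$, a non-zero $\alpha\in\Lambda$ and an element $v\in M$ such that, for all $h\in H$, we have $c(h)\in N$ and
 \[ \alpha\,c(h)=(h-1)v\quad\text{in }M. \]
\end{proposition}

\begin{proof}
 Begin with any $\delta$, and write $c(g)=u^{-1}g(u)$ with $u\in U$. The map $\psi$ extends to an $H$-invariant homomorphism $U\to\Qp$, so $c(H)\subseteq N$. Let $a=\psi(u)$. If $a\in\Zp$, we replace $\delta$ by $\delta s^{-a}$ and $u$ by $us^{-a}$. So we may assume that either $a=0$ or $a\notin\Zp$.

 Let $\widehat M=M\otimes_\Lambda\Qp[[T]]=\varprojlim_k(M/T^kM)[1/p]$. The group $\widehat M\rtimes s^{\Qp}$ is pro-unipotent and metabelian, and it receives a continuous map from $\Pi/\overline{[N,N]}=M\rtimes s^{\Zp}$. So it receives a map from $U$. This map is $H$-equivariant if we set $h(s)=s\,b(h)$, where $b(h)\in M$ is the class of $s^{-1}h(s)$. We have
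 \[ (s\,b(h))^a=s^a\cdot\lambda b(h),\qquad\text{where }\lambda=\frac{(1+T)^a-1}{T}\in\Qp[[T]]. \]
 Indeed, this is clear for positive integers $a$, and modulo $T^k$ both sides are polynomial in $a$. Writing the image of $u$ as $s^a\hat v$ with $\hat v\in\widehat M$, we obtain
 \begin{equation}
  \label{eq:formal}
  c(h)=\lambda\,b(h)+(h-1)\hat v\qquad(h\in H).
 \end{equation}

 Let $Q$ be the fraction field of $\Lambda$. For a field $Q'\supseteq Q$, let $\mathcal H(Q')$ be the space of all maps $H\to M\otimes_\Lambda Q'$, modulo those of the form $h\mapsto(h-1)v$. Choosing a $Q$-basis of $Q'$ shows that $\mathcal H(Q)\otimes_QQ'\to\mathcal H(Q')$ is injective. Taking $Q'=\Qp((T))$, we deduce from \eqref{eq:formal} that
 \[ [c]\otimes1=[b]\otimes\lambda\quad\text{in }\mathcal H(Q)\otimes_QQ'. \]

 If $a=0$, this says that $[c]=0$. If $a\notin\Zp$, then $(1+T)^a=1+aT+\cdots$ does not lie in $\Lambda$, although one of its powers does. Since $\Lambda$ is integrally closed, $\lambda\notin Q$. So $1$ and $\lambda$ are linearly independent over $Q$, and again $[c]=0$. To conclude, clear denominators and multiply by a non-zero element of $\Lambda$ which kills the torsion of $M$.
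\end{proof}

We fix such a path $\delta$. Let $(Y_n,x_n)\to(X_{\Kb},x)$ be the pointed \'etale covering defined by $\psi\bmod p^n$, and let $\Sigma_n\cong\ZZ/p^n$ be its group. The pointed covering and the action of $\Sigma_n$ descend to $L$. The lift of $\delta$ starting at $x_n$ ends at a point $y_n$, which is $L$-rational because $c(H)\subseteq N$.

Let $J_n$ be the Jacobian of $Y_n$, so that $T_pJ_n=\psi^{-1}(p^n\Zp)^{\mathrm{ab}}$. We also write $\sigma$ for the generator of $\Sigma_n$ corresponding to conjugation by $s$. Then $M\to T_pJ_n$ commutes with $\sigma$ and with $H$. We put
\[ \tau=\sigma^{p^{n-1}}\in\Sigma_n,\qquad D_n=(\tau-1)(y_n-x_n)\in J_n(L). \]

\begin{proposition}
 \label{prop:kummer}
 There is an integer $e_0$ such that, for all large $n$, the Kummer class of $p^{e_0}D_n$ in $H^1(L,T_pJ_n)$ is zero.
\end{proposition}

\begin{proof}
 The Kummer class of $y_n-x_n$ is the image of $c|_H$, so it is killed by $\alpha$. By Weierstrass preparation, the valuation of $\alpha(\zeta-1)$ is bounded by some integer $e_0$ as $\zeta$ runs over the roots of unity of large $p$-power order. For large $n$, therefore, $p^{e_0}$ lies in the ideal of $\Lambda$ generated by $\alpha$ and the cyclotomic polynomial $\Phi_{p^n}(\sigma)$. Finally, $(\tau-1)\Phi_{p^n}(\sigma)=\sigma^{p^n}-1$ acts as zero on $J_n$.
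\end{proof}

\subsection{Choice of the tower}
\label{sect:choice}

We need a class $\psi$ which is general enough geometrically, but is defined over a field to which Proposition \ref{prop:division} applies. For the rest of this section we work in the following setting.

\begin{assumption}
 \label{ass}
 The following conditions hold.
 \begin{itemize}
  \item The curve $X$ is (a) proper of genus at least $2$, or (b) an elliptic curve minus its origin, or (c) $\Gm\setminus\{1\}$.
  \item The curve $\overline X$ has a regular semistable model $\mathcal X$ whose special fibre has smooth geometrically connected components and rational nodes. We write $\Gamma$ for its dual graph.
  \item In cases (a) and (b), the largest quotient $B$ of $J_{\Kb}$ by an abelian subvariety which has potentially good reduction is defined over $K$, and has good reduction there. In case (c) we put $B=\Gm$.
 \end{itemize}
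\end{assumption}

Let $\iota:X\to B$ be the natural map, which is non-constant if $B\neq0$. A finite connected covering of $\Gamma$ gives an \'etale covering of $\mathcal X$ with geometrically connected generic fibre. So there is a $G_K$-invariant surjection $\Pi\to H_1(\Gamma,\Zp)$. We put
\[ S=H^1(\Gamma,\Qp)+\iota^*H^1(B_{\Kb},\Qp)\subseteq\Hom(\Pi,\Qp),\qquad L=K(B[p^\infty]). \]
The space $S$ is non-zero, and $G_L$ acts trivially on it. We say that $\psi\in\Hom(\Pi,\Zp)$ \emph{splits near} a point if there is one closed disc in $X_{\Cp}$ about that point over which all the coverings $\psi\bmod p^n$ are trivial.

\begin{proposition}
 \label{prop:choice}
 There is a surjection $\psi:\Pi\to\Zp$ in $S$ with the following properties.
 \begin{enumerate}
  \item If $B\ne0$, then $\psi$ splits neither near $x$ nor near $y$.
  \item In case (a), $\psi$ does not lie in $f^*H^1(E,\Qp)$ for any non-constant map $f$ from $X_{\Kb}$ to an elliptic curve $E$.
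 \end{enumerate}
\end{proposition}

\begin{proof}
 The space $S$ is not a countable union of proper subspaces, and there are only countably many subspaces $f^*H^1(E,\Qp)$. So it suffices to show that each condition removes only proper subspaces of $S$.

 Suppose that $B\neq0$ and that $S$ is spanned by classes which split near $x$. Then for some $i$ the map $\iota'=p^i(\iota-\iota(x))$ lifts through all the coverings $[p^n]:B\to B$ over a single disc $\mathbf D$ about $x$. We may take $\mathbf D$ to be defined over $K$. The lift sending $x$ to $0$ is unique, so it commutes with $G_K$. Hence $\iota'$ maps the infinite set $\mathbf D(K)$ into the finite group $\bigcap_np^nB(K)$. This is impossible, as $\iota'$ is non-constant. The same argument applies to $y$.

 For (2), let $J'=J/f^*E$. Then $J'\neq0$, and $H^1(X_{\Kb},\Qp)=f^*H^1(E,\Qp)\oplus H^1(J',\Qp)$. It is enough to find a non-zero element of $S$ in the second summand. If $J'$ has potentially good reduction, then $J\to J'$ factors through $B$, and the whole summand lies in $S$. Otherwise $J'=\mathcal E/\Omega$ with $\Omega\ne0$, and a surjection $\Omega\to\ZZ$ defines a non-zero class in $H^1(J',\Zp)$. The associated coverings are topological coverings of Berkovich spaces. So are their pullbacks to $X$, which retracts onto $\Gamma$. This class therefore lies in $H^1(\Gamma,\Zp)$.
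\end{proof}

We apply \S\ref{sect:tower} to this $\psi$ and this $L$. The \emph{length} of an element of $\ZZ[\Sigma_n]$ is the sum of the absolute values of its coefficients. In the next two subsections we find non-zero elements of bounded length which kill $y_n-x_n$.

\subsection{Towers which do not split locally}

\begin{proposition}
 \label{prop:nonsplit}
 If $B\ne0$, there is an integer $r\ge1$ such that $rD_n=0$ for all large $n$.
\end{proposition}

\begin{proof}
 Both $J_n$ and $D_n$ are defined over a finite extension of $K$ inside $L$. By Propositions \ref{prop:kummer} and \ref{prop:division}, $D_n$ is torsion for large $n$. Proposition \ref{prop:schwarz} applies to $J_n$: it is an abelian variety in case (a), an extension of an elliptic curve of good reduction by a torus in case (b), and a torus in case (c). So it suffices to show that fixed multiples of $(\tau-1)x_n$ and $(\tau-1)y_n$ lie in the torsion-free group $J_n^\circ$. We treat $x$; the argument for $y$ is identical.

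 Work over $\Cp$, and fix an isomorphism $\Zp\cong\Zp(1)$. Over a closed disc about $x$, the covering $Y_n$ is given by $w^{p^n}=f_n$, for a unit $f_n$ with $f_n(x)=1$. We have $f_{n+1}=f_nu_n^{p^n}$ for units $u_n$ with $u_n(x)=1$. On any strictly smaller disc, $|u_n-1|$ is bounded by a constant less than $1$ which does not depend on $n$. So the products $\prod_{i\ge n}u_i^{p^{i-n}}$ converge there, and the $f_n$ tend to a unit $f$ such that each $f/f_n$ is a $p^n$-th power. Thus a single function $f$ defines the whole tower over this disc.

 Since $\psi$ does not split near $x$, the function $f$ is non-constant. Shrinking again, we obtain a closed disc $\mathbf D$ with a coordinate $t$, vanishing at $x$, such that $f=1+t^k$ for some $k\ge1$. The preimage of $\mathbf D$ in $Y_n$ is
 \[ \{(t,w):\ t\in\mathbf D,\ w^{p^n}=1+t^k\}. \]
 We may arrange that $x_n=(0,1)$. Then $\tau x_n=(0,\zeta)$ for a primitive $p$-th root of unity $\zeta$.

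 Fix $R\in|\Cp^\times|$ with $|\zeta-1|<R<1$. For large $n$, the map $w\mapsto w^{p^n}$ sends the disc $|w-1|\le R$ into $f(\mathbf D)$. The fibres of $w$ then form an analytic family of effective divisors $Z(w)$ of degree $k$ on $Y_n$, parametrized by that disc, with $Z(1)=kx_n$ and $Z(\zeta)=k\,\tau x_n$. Apply Proposition \ref{prop:schwarz} to the map $w\mapsto Z(w)-Z(1)\in J_n$, with $\rho=|\zeta-1|/R$. We get $p^ek(\tau-1)x_n\in J_n^\circ$, where $e$ and $k$ are independent of $n$.
\end{proof}

\begin{remark}
 The description of a $\Zp(1)$-tower by one function on a small disc is familiar from Lepage's work on resolution of nonsingularities \cite{Lep}. The argument above needs no information about the stable reduction of $Y_n$.
\end{remark}

\subsection{Towers coming from the dual graph}

\begin{proposition}
 \label{prop:graph}
 If $B=0$, then for all large $n$ there is a non-zero $\theta_n\in\ZZ[\Sigma_n]$, of length bounded independently of $n$, such that $\theta_n(y_n-x_n)=0$ in $J_n$.
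\end{proposition}

\begin{proof}
 Here $L=K$. By Proposition \ref{prop:kummer}, $p^{e_0}D_n$ is a torsion point of $J_n(K)$ of order prime to $p$.

 The class $\psi$ lies in $H^1(\Gamma,\Zp)$, so it defines connected $\Sigma_n$-coverings $\Gamma_n\to\Gamma$. The curve $\overline Y_n$ has a regular semistable model with dual graph $\Gamma_n$, whose components are copies of those of $\mathcal X$. We use Raynaud's description of the N\'eron model of the Jacobian $\overline J_n$ of $\overline Y_n$ \cite[\S\S9.2, 9.5, 9.6]{BLR}. Its component group is a subgroup of the cokernel of the Laplacian $\Delta_n$, acting on the free abelian group on the vertices of $\Gamma_n$. The identity component of its special fibre is an extension of the product of the Jacobians of the components by a split torus.

 The group on which $\Delta_n$ acts is a free $\ZZ[\Sigma_n]$-module, with one generator for each vertex of $\Gamma$. The entries of the matrix of $\Delta_n$ have bounded length. So the determinant $\vartheta_n\in\ZZ[\Sigma_n]$ of this matrix has bounded length, and it kills the component group. Since $\Gamma_n$ is connected, the kernel of $\Delta_n$ consists of the constant functions. Hence $\chi(\vartheta_n)\ne0$ for every non-trivial complex character $\chi$ of $\Sigma_n$. Taking $\chi$ faithful shows that $\vartheta_n(\tau-1)\ne0$.

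 Let $\mathbf F_q$ be the residue field of $K$, and let $r$ be the product of the numbers of $\mathbf F_q$-points of the Jacobians of the components of $\mathcal X$. Then $(q-1)r$ kills the $\mathbf F_q$-points of the identity component. The kernel of reduction is a pro-$p$ group, so $(q-1)r\,p^{e_0}\vartheta_nD_n$ maps to zero in $\overline J_n$. The kernel of $J_n\to\overline J_n$ is a split torus, because any cusps of $Y_n$ are $K$-rational, and its prime-to-$p$ torsion over $K$ is killed by $q-1$. So we may take $\theta_n=(q-1)^2r\,p^{e_0}\vartheta_n(\tau-1)$.
\end{proof}

\subsection{Functions of bounded degree}

The next statement is a simple case of the analysis of gonality in towers by Cadoret and Tamagawa \cite{CT}. We include a proof.

\begin{proposition}
 \label{prop:gonality}
 In case (a), the gonality of $Y_n$ over $\Kb$ tends to infinity with $n$.
\end{proposition}

\begin{proof}
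 Suppose that infinitely many $Y_n$ carry a non-constant function of degree at most $d$. For such an $n$, let $Y_n\to C_n$ correspond to the subfield generated by all the $\Sigma_n$-conjugates of this function. This map has degree at most $d$. Each conjugate which enlarges a subfield at least halves its index, so at most $1+\log_2d$ conjugates generate $\Kb(C_n)$. Each of them has degree at most $d$ on $C_n$. Hence the genus of $C_n$ is bounded in terms of $d$.

 The group $\Sigma_n$ acts on $C_n$ with kernel $\Sigma_n'$ of order at most $d$. By Hurwitz's bound, $C_n$ has genus at most $1$ for large $n$. If $\sigma$ fixed a point of $C_n$, then $\Sigma_n$ would act freely on a fibre with at most $d$ points, which is impossible for large $n$. So $C_n$ has genus $1$ and $\sigma$ acts on it by a translation.

 We obtain a map $f_n$ of degree at most $d$ from $X_{\Kb}$ to the genus one curve $E_n=C_n/\Sigma_n$, and $Y_n/\Sigma_n'$ is the pullback of the \'etale covering $C_n\to E_n$. Thus $\psi\bmod p^{n-i}$ is pulled back from $E_n$, for a constant $i$. The endomorphism $\epsilon_n=f_n^*f_{n*}$ of $J$ therefore satisfies
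 \[ \epsilon_n\psi\equiv(\deg f_n)\,\psi\pmod{p^{n-i}}. \]
 It is fixed by the Rosati involution, and $\operatorname{tr}(\epsilon_n^2)=2(\deg f_n)^2\le2d^2$. The trace form is positive definite, so only finitely many endomorphisms occur. One of them, say $f^*f_*$, occurs infinitely often. Then $f^*f_*\psi=(\deg f)\psi$, contrary to Proposition \ref{prop:choice}(2).
\end{proof}

\section{Application to separation of points}

\subsection{Injectivity}

The definitions of \S1.1 make sense over any field of characteristic $0$.

\begin{theorem}
 \label{thm:main}
 Let $X$ be a hyperbolic curve over a sub-$p$-adic field $K$, and let $x,y\in X(K)$. If $x\sim y$, then $x=y$. In other words, the metabelian $\Qp$-unipotent Kummer map is injective on $X(K)$, and hence so is the full $\Qp$-unipotent Kummer map.
\end{theorem}

\begin{proof}
 Suppose that $x\sim y$ and $x\ne y$. We may assume that $K$ is finitely generated over $\Qp$. Spread out $\overline X$, its cusps, and the points $x$ and $y$ over a smooth connected $\Qp$-variety with function field $K$, so that the curve is smooth, the cuspidal divisor is \'etale, and the two sections are disjoint from it and from each other. The action of $G_K$ on paths factors through its quotient, the fundamental group of this variety. So a fixed path specializes to a fixed path at any closed point. We may thus assume that $K$ is finite over $\Qp$. After enlarging $K$ and filling in cusps, we may also suppose that Assumption \ref{ass} holds.

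 Choose $\psi$ as in Proposition \ref{prop:choice}. For all large $n$ we have a non-zero $\theta_n\in\ZZ[\Sigma_n]$, of length at most a constant $d$, such that $\theta_n(y_n-x_n)=0$ in $J_n$. This is Proposition \ref{prop:graph} if $B=0$, and we take $\theta_n=r(\tau-1)$ from Proposition \ref{prop:nonsplit} otherwise.

 The points $x_n$ and $y_n$ lie in distinct free orbits of $\Sigma_n$, so $\theta_n(y_n-x_n)$ is a non-zero divisor. It is therefore the divisor of a non-constant function $g_n$ on $\overline Y_n$ which has degree at most $d$ and equals $1$ at every cusp.

 In case (a) this contradicts Proposition \ref{prop:gonality}. In cases (b) and (c), the covering extends to an \'etale covering of the elliptic curve or of $\Gm$. So $Y_n$ has at least $p^n$ cusps, and $g_n-1$ has at least $p^n$ zeros. This is impossible once $p^n>d$.
\end{proof}

Since $\Pi\to U$ factors through the maximal metabelian quotient of $\Pi$, we obtain a sharper form of Theorem \ref{thm:moc}, with an independent proof.

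\begin{corollary}
 Two rational points of a hyperbolic curve over a sub-$p$-adic field which are joined by a Galois-fixed path in the maximal metabelian pro-$p$ quotient are equal.
\end{corollary}

\subsection{Finite depth}

\begin{theorem}
 \label{thm:depth}
 Let $X$ be a hyperbolic curve over a finite extension $K$ of $\Qp$.
 \begin{enumerate}
  \item There is an $m$ such that $j_m$ is injective on $X(K)$.
  \item Suppose that $X$ is proper of genus at least $3$, and is not a curve of genus $3$ which is both hyperelliptic and bielliptic over $\Kb$. Then there is a single $m$ such that $j_m$ is injective on $X(K')$ for every finite extension $K'/K$.
 \end{enumerate}
\end{theorem}

\begin{proof}
 By Theorem \ref{thm:main} and Proposition \ref{prop:limit}, each pair of distinct points is separated in some finite depth, and it stays separated in that depth over all finite extensions. So it suffices to show that only finitely many pairs $x\neq y$ satisfy $x\sim_2y$. For such a pair, $y-x$ is torsion in $J$.

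 For (1), we reduce as before to the three curves of Assumption \ref{ass}. The torsion subgroup of $J(K)$ is finite. In case (a), the map $(x,y)\mapsto y-x$ has finite fibres away from the diagonal. In case (c), the two ratios $y/x$ and $(1-y)/(1-x)$ determine a pair of distinct points.

 In case (b), write $X=E\setminus\{0\}$, and let $r\geq1$ kill the torsion of $E(K)$. Let $\mathcal L^\times$ be the $\Gm$-torsor of $\mathcal L=\mathcal O_E((0))$. The isomorphism $[r]^*\mathcal L\cong\mathcal L^{\otimes r^2}$ and the canonical section of $\mathcal L^{\otimes r^2}$ give a map $\nu:X\to\mathcal L^\times$ lying over $[r]$. The unipotent fundamental group of $\mathcal L^\times$ is a central extension of $V_pE$ by $\Qp(1)$.

 Suppose that $x\sim_2x+t$, with $t\neq0$ torsion. Then $\nu(x)$ and $\nu(x+t)$ lie in one fibre of $\mathcal L^\times$ and are joined by a fixed unipotent path. Its image in $V_pE$ is a fixed loop, and so is zero. Hence the path lies in the fibre, and $\nu(x+t)/\nu(x)$ is a root of unity in $K$. As a function of $x$, this ratio has divisor $r^2((-t)-(0))$, so it is non-constant. This leaves finitely many $x$ for each of the finitely many $t$.

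 For (2), Baker and Poonen \cite{BP} show that these curves have only finitely many torsion packets with more than one element, and each packet is finite by the Manin--Mumford theorem. So only finitely many pairs of distinct points of $X(\Kb)$ have torsion difference.
\end{proof}

\begin{remark}
 For a curve with good reduction over $\Qp$, the comparison in \cite{Kim} turns Theorem \ref{thm:depth}(1) into the statement that the de Rham unipotent Albanese map of some finite depth is injective on integral points. So finitely many of its coordinates, which are iterated Coleman integrals, separate these points, including points in different residue discs. The proof gives no explicit bound for the depth.
\end{remark}

\end{document}
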